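\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\divi}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[$\Q$-smoothings of $\Q$-Fano threefolds]
{On $\Q$-smoothings of $\Q$-Fano threefolds with an anticanonical divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $\Q$-Fano $3$-fold $X$ with terminal singularities and $|{-}K_X|\neq\emptyset$ has a deformation whose general fiber has only quotient singularities. Nothing is assumed about the Picard number, the degree, or the singularities of the anticanonical divisor. This settles the $\Q$-smoothing conjecture of Alt{\i}nok--Brown--Reid except when $h^0(X,-K_X)=0$.
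\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$ throughout.

\subsection{$\Q$-smoothing of $\Q$-Fano $3$-folds}
A projective $3$-fold $X$ with terminal singularities is called a {\it $\Q$-Fano $3$-fold} if $-K_X$ is ample, and a {\it weak $\Q$-Fano $3$-fold} if $-K_X$ is nef and big. We require neither $\Q$-factoriality nor Picard number one. A {\it $\Q$-smoothing} of $X$ is a deformation over a disc whose general fiber has only quotient singularities. A member of $|{-}K_X|$ is called an {\it elephant}.

According to a conjecture of Alt{\i}nok--Brown--Reid (\cite[4.8.3]{ABR}), every $\Q$-Fano $3$-fold has a $\Q$-smoothing. The Gorenstein case is due to Namikawa (\cite{Na}), and the case where $-K_X$ is numerically a Cartier divisor was studied by Minagawa (\cite{Mi}). Sano proved the conjecture when all singularities are ordinary (\cite{S1}), and when some elephant has only isolated singularities (\cite[Theorem 1.3]{S3}). For an arbitrary $X$, he found a deformation in which the only non-quotient points are {\it $A_{1,2}/4$-singularities} (\cite[Theorem 1.1]{S2}). These are the points isomorphic to
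\begin{equation}\label{eq:A}
V/\Z_4,\qquad V:=(xu+y^2+z^3=0)\subset\C^4,
\end{equation}
where $\Z_4$ acts on $(x,u,y,z)$ with characters $(1,1,3,2)$. The coboundary map used in \cite{S2} vanishes at such a point, so that method cannot remove it. We remove these points as soon as an elephant exists.

\begin{thm}\label{thm:main}
Let $X$ be a $\Q$-Fano $3$-fold such that $|{-}K_X|\neq\emptyset$.

Then $X$ has a $\Q$-smoothing.
\end{thm}

\begin{rem}
We do not prove the conjecture when $|{-}K_X|=\emptyset$. See Remark \ref{rem:left}.
\end{rem}

\subsection{Methods of the proof}
Suppose that an $A_{1,2}/4$-singularity $p$ survives on a very general deformation $X$. By duality, we obtain a cohomology class $\alpha$ of $\Omega^1_X\otimes\omega_X$ which is singular at $p$. A logarithmic vanishing theorem represents $\alpha$ by a polar part along a fixed component of $|{-}K_X|$. This forces $X$ to have a unique elephant $S$, which is non-normal at $p$ (Section \ref{sec:class}).

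To control $S$, we use two Euler characteristics which are monotone under terminal flips (Section \ref{sec:euler}). The first shows that a general elephant is irreducible. The second is an expected number of moduli. With it, we show that a point of large index cannot lie on the non-normal locus of $S$, since otherwise $X$ would have a weak $\Q$-Fano model with fewer moduli than $X$ itself (Section \ref{sec:extract}). The Riemann--Roch theorem on the conductor of $S$ then leaves only two possible shapes of $S$ near $p$, and we exclude both (Section \ref{sec:proof}).

The Riemann--Roch argument for irreducibility is due to Alexeev in Picard number one (\cite[2.18]{Al}, see also \cite[Section 3.1]{CJ}). The reduction to general flips by deformation comes from \cite{Mo} and \cite{KM92}. The calculus of baskets is that of \cite{CC}. A count of moduli related to our second invariant appears in \cite{BF}.

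\section{Two Euler characteristics}\label{sec:euler}

Let $Y$ be a projective terminal $3$-fold with $H^i(Y,\cO_Y)=0$ for $i>0$. Let $Y^\circ$ be its smooth locus and $T^1_Y=H^1(Y^\circ,\Theta)$ its space of first order deformations. We put $\cF_Y:=(\Omega^1_Y\otimes\omega_Y)^{**}$. The index one cover of a point of $Y$ is smooth or an isolated hypersurface singularity, so its sheaf $\Omega^1$ is reflexive. Thus $\cF_Y$ is locally the invariant part of $\Omega^1\otimes\omega$ on this cover. The superscript $\#$ will denote preimages in such covers.

Since $\omega_Y$ has depth $3$, we have $\Ext^i(\cF_Y,\omega_Y)=H^i(Y^\circ,\Theta)$ for $i\le1$. Hence
\begin{equation}\label{eq:dual}
H^2(Y,\cF_Y)^*\simeq T^1_Y,\qquad H^3(Y,\cF_Y)^*\simeq H^0(Y,\Theta_Y).
\end{equation}
For a $\Q$-Cartier Weil divisor $D$, we define
\begin{align*}
q(D)&:=\chi(D)-\chi(D+K_Y)=\chi(D)+\chi(-D),\\
\tau(Y)&:=\chi(\cF_Y)-\chi(2K_Y)=\chi(\cF_Y)+\chi(-K_Y).
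\end{align*}
The even part of Reid's Riemann--Roch formula (\cite[10.2]{YPG}) reads
\begin{equation}\label{eq:RR}
q(D)=2-\frac12K_Y\cdot D^2-\sum_{(b,r)}\frac{\overline{ib}\,(r-\overline{ib})}{2r}.
\end{equation}
Here $(b,r)$ runs over the basket of $Y$, we have $D\sim iK_Y$ near the corresponding point, and the bar is the residue modulo $r$. The function $\{t\}(1-\{t\})$ is subadditive, with equality only if one of the two arguments is an integer. Therefore
\begin{equation}\label{eq:super}
q(D+D')\ge q(D)+q(D')-2-K_Y\cdot D\cdot D',
\end{equation}
and equality implies that one of $D,D'$ is Cartier at each point of $Y$.

We first compare these numbers on two models. Let $Y_1,Y_2$ be terminal $3$-folds which are proper over a germ $(Z,o)$ of a rational singularity and isomorphic to $Z$ outside $o$. Suppose that we have elephants $S_i\subset Y_i$ which are crepant partial resolutions of one Du Val germ $S_Z\subset Z$. We write $\partial$ for an Euler characteristic on $Y_1$ minus the corresponding one on $Y_2$. It is computed from direct images on $Z$, so it makes sense for germs.

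Let $\rk S_i$ be the number of exceptional curves of the minimal resolution $\tilde S\to S_i$. Let $\nu(S_i)$ be $\rk S_i$ minus the total dimension of the invariant parts of $T^1$ of the germs $S_i^\#$. We call $S_i$ {\it quasi-smooth} if these germs are smooth. Let $\underline\Omega^1$ be the first graded piece of the Du Bois complex.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item[(i)] If $S_1\simeq S_Z$, then $\partial q(D)\ge0$ for $\Q$-Cartier Weil divisors $D$ on $Y_1$ and $Y_2$ which agree outside $o$.
\item[(ii)] If $Y_1$ has only quotient singularities and $S_1$ is quasi-smooth, then
\[
\partial\tau\le\partial\chi(\underline\Omega^1)-\rk S_1+\nu(S_2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\partial q(D)=\partial\chi(\cO_S(D))$, where $\cO_S(D):=\cO(D)/\cO(D+K)$ is a reflexive sheaf on the elephant. The direct image of $\cO_{S_2}(D)$ is a subsheaf of $\cO_{S_1}(D)$. So $\partial q(D)$ is the sum of its colength and the length of an $R^1$.

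(ii) On index one covers, we have exact sequences
\[
0\to\Omega^1(K)\to\Omega^1\to\Omega^1|_{S^\#}\to0,\qquad
0\to\cO_{S^\#}(K)\to\Omega^1|_{S^\#}\to\Omega^1_{S^\#}\to0.
\]
Let $\mathcal A$ be the invariant part of $\Omega^1_{S^\#}$, and let $\Omega^{[1]}$ denote reflexive differentials. Since $\partial\chi(K)=0$, we obtain $\partial\tau=\partial\chi(\Omega^{[1]})-\partial\chi(\mathcal A)$.

The sheaf $\Omega^1_{S^\#}$ is torsion free, and its cokernel in $\Omega^{[1]}_{S^\#}$ is dual to $T^1_{S^\#}\otimes\omega_{S^\#}$. Moreover $\omega_{S^\#}$ has an invariant generator, and $\chi(\Omega^{[1]}_{S_i})$ exceeds $\chi(\Omega^1_{\tilde S})$ by $\rk S_i$. Hence $\partial\chi(\mathcal A)=\rk S_1-\nu(S_2)$.

Finally, $\underline\Omega^1=\Omega^{[1]}$ on $Y_1$. On $Y_2$, we have $\mathcal H^0\underline\Omega^1\subset\Omega^{[1]}$ and $\mathcal H^2\underline\Omega^1=0$, as for any isolated rational $3$-fold singularity (cf.\ \cite[Section 1]{NS}, \cite{St}). Thus $\partial\chi(\Omega^{[1]})\le\partial\chi(\underline\Omega^1)$.
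\end{proof}

\begin{prop}\label{prop:flip}
Assume that $Y$ is $\Q$-factorial. Let $Y\dashrightarrow Y^+$ be the flip or the flop of an extremal contraction $f\colon Y\to Z$.

Then $q(D)\ge q(D^+)$ for every Weil divisor $D$. In the case of a flip, we also have $\tau(Y)<\tau(Y^+)$.
\end{prop}

\begin{proof}
({\bf Step 1}) We reduce to an irreducible exceptional curve. In the analytic category, we can flip (or flop) one irreducible curve over $Z$ at a time (cf.\ \cite[Section 8]{Km1}, \cite{Ko}). After finitely many steps, we reach a space $Y_m$ with a small morphism $g\colon Y_m\to Y^+$ for which $K$ and $D$ are numerically trivial. By the relative Kawamata--Viehweg vanishing theorem, $q(D)$ and $\chi(2K)$ are the same on $Y_m$ and $Y^+$. The difference $\chi(\cF_{Y^+})-\chi(\cF_{Y_m})$ is the length of $R^1g_*\cF_{Y_m}$, which is non-negative. So it is enough to treat the germ of $Y$ along an irreducible exceptional curve $C$.

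({\bf Step 2}) The contraction extends to any deformation of such a germ over a disc. The flip or flop exists in the family and commutes with base change (\cite[11.4, 11.7, 11.10]{KM92}). Assume that $D$ extends. The sheaves defining $q$ and $\tau$ then extend on both sides to reflexive sheaves which are flat over the disc and restrict to the same sheaves on the fibers. For $\cF$, we use the relative differentials of the index one covers.

The two sides have the same direct image on the contracted family, and the sheaves $R^1$ are finite over the disc. Thus the total value of $\partial\chi$ on a fiber is the difference of the ranks of these two sheaves $R^1$. Hence $\partial q(D)$ and $\partial\tau$ are constant in the family.

({\bf Step 3}) The germ has a Du Val elephant $S$. For a flip, this is \cite[Theorem 1.7]{KM92}. For a flop, we pull back a general elephant of the terminal germ $Z$. We claim that, after a deformation, $S$ contains no compact curve.

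Suppose that $C\subset S$. Near a general point of $C$, choose coordinates $(t_1,t_2,t_3)$ such that $S=(t_3=0)$, $C=(t_2=t_3=0)$, and a generator of $\omega_Y(S)\simeq\cO_Y$ is $dt_1\wedge dt_2\wedge dt_3/t_3$. As in \cite[Section 1b]{Mo}, cut the germ along a small circle $|t_1|=\epsilon$ and reglue it by
\[
t_2\longmapsto t_2+\lambda/t_1.
\]
This gives a locally trivial deformation $(Y_\lambda,S_\lambda)$, to which $\cO(D)$ extends. The $3$-form is preserved, so $S_\lambda$ is an elephant and carries its residue $\omega_\lambda$.

The second homology of the minimal resolution of $S_\lambda$ is generated by the exceptional curves and the class $[C]$. The latter is represented by the two pieces of $C$, joined by the cylinder $\{|t_1|=\epsilon,\ t_2=\theta\lambda/t_1,\ 0\le\theta\le1\}$. Hence $\int_{[C]}\omega_\lambda=\pm2\pi\sqrt{-1}\lambda$. The class of a compact curve on $S_\lambda$ would contain $[C]$ with a positive coefficient, as we see from the degree of a relatively ample line bundle. Its period must be zero. So there is no such curve for $\lambda\ne0$.

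({\bf Step 4}) Now $S$ maps isomorphically to its image, since $R^1f_*\omega_Y=0$. Its transform $S^+$ is a crepant partial resolution of $S$. Lemma \ref{lem:local} (i) gives the inequality for $q$.

In the case of a flip, we deform further so that $Y$ has only quotient singularities. This is possible since local $\Q$-smoothings extend to the germ (\cite[11.4]{KM92}). The elephant extends because $R^1f_*\cO(-K_Y)=0$. Flipping curves remain, because $\partial\chi(nK)$ is constant by the argument of Step 2 and nonzero for large $n$.

Let us work near one connected exceptional curve, with $c$ components on $Y$ and $c^+$ components on $Y^+$. The elephant meets it in a finite set, and the Picard group of the germ is discrete. So we may perturb the local equations and assume that $S$ is quasi-smooth. The surface $S^+$ contains the flipped curves, hence $\rk S=c^++\rk S^+$. Lemma \ref{lem:local} (ii) gives
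\[
\partial\tau\le(c^+-c)-\rk S+\rk S^+=-c<0.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:div}
Let $f\colon Y\to X$ be a $K_Y$-negative extremal contraction of a divisor $F$ to a point $P$.
\begin{enumerate}
\item[(i)] If $P$ is a smooth point or an $A_{1,2}/4$-singularity, then $\tau(Y)<\tau(X)$.
\item[(ii)] If $P$ is a singular point of quotient type, then $\tau(Y)\le\tau(X)$ and $q(D)\le q(f_*D)$ for every $\Q$-Cartier Weil divisor $D$. Moreover $Y$ has only quotient singularities along $F$.
\end{enumerate}
\end{prop}

\begin{proof}
The morphism $f$ is a weighted blow-up. The weights are $(1,a,b)$ at a smooth point (\cite{Kk1}) and $\frac1r(1,a,r-a)$ at a point of type $\frac1r(1,a,r-a)$ (\cite{Km2}). At the point (\ref{eq:A}), they are $\frac14(5,1,3,2)$, up to exchanging $x$ and $u$ (\cite{Ha}, \cite{Kk2}).

In each case, $Y$ has quotient singularities along $F$, and $F$ is a rational surface with quotient singularities and $b_2=1$. Thus $\partial\chi(\underline\Omega^1)=-1$ for $(Y_1,Y_2)=(Y,X)$. The following local elephants $S$ have quasi-smooth transforms $S_Y\in|{-}K_Y|$.
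\[
\begin{array}{c|c|c|c|c}
P&S&\text{type of }S&\nu(S)&\rk S_Y\\ \hline
\text{smooth}&x_2x_3+x_1^{a+b}=0&A_{a+b-1}&0&a+b-2\\
\frac1r(1,a,r-a)&x_1=0&A_{r-1}&r-1&r-2\\
A_{1,2}/4&x+u=0&D_5&4&4
\end{array}
\]
In the last row, the invariant part of $T^1_{S^\#}$ is spanned by $z$, and $S_Y$ has one point of type $A_4$. Now we apply Lemma \ref{lem:local} (ii). For the inequality on $q$, we apply Lemma \ref{lem:local} (i) with $(Y_1,Y_2)=(X,Y)$.
\end{proof}

\begin{prop}\label{prop:eff}
Let $Y$ be a $\Q$-factorial weak $\Q$-Fano $3$-fold and $\pi$ the morphism to its anticanonical model. Let $D$ be a prime divisor with $h^0(K_Y+D)=0$. Assume either that $D$ is not $\pi$-exceptional, or that $D$ is the only $\pi$-exceptional divisor and $\pi(D)$ is a point.

Then $q(D)\ge h^0(D)$.
\end{prop}

\begin{proof}
By \cite{BCHM}, we can run a minimal model program for any divisor on $Y$. In the first case, we follow the divisors $-K_Y+\lambda D$ as $\lambda$ increases from $0$ to $1$. Every ray that we meet is negative for $D$ and non-positive for $K$. After flips and flops, either $D-K$ is nef and big, or $D$ is contracted by a $K$-negative extremal contraction $g$. In the second case, we perform flops to make $-D$ nef over the anticanonical model, and we let $g$ be the morphism to that model. By Proposition \ref{prop:flip}, it is enough to prove the inequality on the last model.

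We have $h^2(\cO_D)=h^0(K+D)=0$, so $\chi(-D)=h^1(\cO_D)\ge0$. We also have $h^3(D)=0$. It remains to show that $h^1(D)=0$. This is clear if $D-K$ is nef and big. Otherwise, note that $h^1(D)=h^2(K-D)=h^1(\cO_D(K))$. The relative vanishing theorem for $K$ and $K-D$ gives $R^1g_*\cO_D(K)=0$. The sheaf $g_*\cO_D(K)$ has finite support, since $g(D)$ is a point or $K$ is negative on the fibers. Hence $h^1(\cO_D(K))=0$.
\end{proof}

\begin{cor}\label{cor:prime}
A general elephant of a $\Q$-factorial $\Q$-Fano $3$-fold $X$ with $|{-}K_X|\ne\emptyset$ is irreducible and reduced.
\end{cor}

\begin{proof}
Put $H:=-K_X$. Suppose that a general elephant is $S=D_1+\dots+D_k$, with $D_i$ prime and $k\ge2$. Then $\dim|H|\le\sum\dim|D_i|$. For $0<G<S$, the Hodge index theorem gives
\[
H\cdot G\cdot(S-G)\ge H^2\cdot G-(H^2\cdot G)^2/H^3>0.
\]
So we can order the $D_i$ in such a way that $H\cdot(D_1+\dots+D_{i-1})\cdot D_i>0$ for all $i\ge2$. Since $q$ takes integer values, (\ref{eq:super}) and Proposition \ref{prop:eff} give
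\[
q(H)-1\ge\sum(q(D_i)-1)\ge\dim|H|.
\]
This contradicts $q(H)=\chi(H)-\chi(\cO_X)=\dim|H|$.
\end{proof}

\section{The obstruction class and its polar part}\label{sec:class}

From now until the end of the proof of Theorem \ref{thm:main}, we suppose that the theorem is false.

\begin{lem}\label{lem:general}
There is a $\Q$-Fano $3$-fold $X$ with $|{-}K_X|\neq\emptyset$ which satisfies the following.
\begin{enumerate}
\item[(a)] $X$ has only quotient singularities and $A_{1,2}/4$-singularities. In particular, it is $\Q$-factorial.
\item[(b)] $X$ has an $A_{1,2}/4$-singularity $p$ such that $T^1_X\to T^1_{(X,p)}$ is zero.
\item[(c)] If $Y\dashrightarrow X$ is a birational contraction from a projective terminal $3$-fold, then $\dim T^1_Y\ge\dim T^1_X$ and $h^0(\Theta_Y)\le h^0(\Theta_X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Deformations of a $\Q$-Fano $3$-fold are unobstructed (\cite{S1}). So a counterexample lies in an algebraic family of $\Q$-Fano $3$-folds over a smooth irreducible base $B$ which is versal at every point. We may take an open subset of a Hilbert scheme for $B$. The number $h^0(-K)=\chi(-K)$ is constant in this family. Let $X$ be the fiber over a very general point $b$.

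Then (a) follows from \cite[Theorem 1.1]{S2} and the factoriality of $V$. Since there is no $\Q$-smoothing, $X$ has an $A_{1,2}/4$-singularity $p$, and it persists in all nearby fibers. In the semi-universal deformation $xu+y^2+z^3+tz=0$ of $(X,p)$, only the fiber $t=0$ has such a point. This gives (b).

Since $b$ is generic over a countable field of definition of the family, the map $Y\dashrightarrow X$ spreads out over a neighborhood of $b$. Let $U\subset X^\circ$ be an open subset which is also open in $Y$ and whose complement in $X$ has codimension at least $2$. The two Kodaira--Spencer maps agree after restriction to $H^1(U,\Theta)$. The one for $X$ is surjective, and $T^1_X\to H^1(U,\Theta)$ is injective. This proves the first inequality of (c). The second follows by restricting vector fields to $U$.
\end{proof}

Here we used that $H^1$ of a locally free sheaf on a manifold injects when a closed analytic subset of codimension at least $2$ is removed. We use this again below without comment.

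We fix $X$ and $p$ as in the lemma, and put
\[
H:=-K_X,\qquad q_n:=q(nH)=h^0(nH)-h^0((n-1)H)\quad(n\ge1).
\]
Let $\C^*$ act on $V$ with {\it weights} $(3,3,3,2)$ on $(x,u,y,z)$. The generator $\Omega:=du\wedge dy\wedge dz/u$ of $\omega_V$ has weight $5$ and character $1$. Near $p$, a section of $nH$ is $g\,\Omega^{-n}$ for a function $g$ of character $n$ modulo $4$. Its {\it weight} is the lowest weight occurring in $g$. The monomials of character $1$ have odd weights, and the first of them are
\begin{equation}\label{eq:mono}
x,\ u\ \ (\text{weight }3),\qquad yz\ \ (\text{weight }5),\qquad xz^2,\ uz^2\ \ (\text{weight }7).
\end{equation}

\begin{lem}\label{lem:alpha}
There is a class $\alpha\in H^1(X\setminus\{p\},\cF_X)$ which is nonzero near $p$. On $V\setminus\{0\}$, it equals $\alpha_0\otimes\Omega$ for a class $\alpha_0\in H^1(V\setminus\{0\},\Omega^1)$ of weight $-1$.
\end{lem}

\begin{proof}
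By (\ref{eq:dual}) and local duality, $H^2_p(\cF_X)\to H^2(X,\cF_X)$ is dual to the map in (b). So it is zero, and $H^1(X\setminus\{p\},\cF_X)\to H^2_p(\cF_X)$ is surjective. The space $T^1_{(X,p)}$ is spanned by the deformation $z$, which has weight $2-6=-4$. Thus its dual has weight $4=-1+5$.
\end{proof}

We construct polar parts in a slightly more general setting. Let $Y$ be a $\Q$-factorial projective terminal $3$-fold and $\mu\colon W\to Y$ a resolution with SNC exceptional divisor $\Sigma_0$. Let $E\ge0$ be a $\mu$-exceptional $\Q$-divisor such that $-\mu^*K_Y-E$ is big. For an SNC divisor $\Sigma\supset\Sigma_0$ and a $\Q$-divisor $N$ supported on $\Sigma$, put
\[
\cG(\Sigma,N):=\Omega^1_W(\log\Sigma)(\lfloor\mu^*K_Y+N\rfloor),\qquad\cG:=\cG(\Sigma_0,E).
\]
These are subsheaves of the sheaf $\mathcal K$ of rational sections of $\Omega^1\otimes\omega$. Local sections of $\cF_Y$ pull back to sections of $\cG$. We call an effective $\Q$-divisor $\Delta\sim_\Q-K_Y$ {\it admissible} if $\mu^*\Delta\ge E$. We freely replace $W$ by a higher model and $E$ by its pull-back.

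\begin{prop}\label{prop:polar}
Let $\beta\in H^1(W,\cG)$ be nonzero on $W\setminus\Sigma_0$. Then there is a section $\rho$ of $\mathcal K/\cG$ with the following properties.
\begin{enumerate}
\item[(i)] For every admissible $\Delta$, and for $W$ and $\Sigma$ large enough, $\rho$ is a section of $\cG(\Sigma,\mu^*\Delta)/\cG$ with coboundary $\beta$.
\item[(ii)] There is a prime divisor of $Y$ along which $\rho\ne0$.
\item[(iii)] Let $D$ be any such divisor and $\Delta$ an admissible divisor. If the coefficient of $D$ in $\Delta$ is less than $1$, then $\rho$ has a logarithmic pole along $D$, and its residue $\rho_D$ is a nonzero rational section of $\omega_Y|_D$. If the coefficient is $0$, then $\divi\rho_D=-\Delta$ on the normalization of $D$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the $\Q$-divisors $N\ge E$ supported on $\Sigma$ such that $A:=-\mu^*K_Y-N$ is ample. They form a convex set, which is nonempty for suitable $W$ and $\Sigma$. We use the logarithmic Akizuki--Nakano vanishing theorem in the form dual to the main theorem of \cite{AMPW}: for an ample $\Q$-divisor $A$ with fractional part supported on $\Sigma$,
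\[
H^i(W,\Omega^j_W(\log\Sigma)(-\lceil A\rceil))=0\qquad(i+j<3).
\]
Thus $H^0$ and $H^1$ of $\cG(\Sigma,N)$ vanish, and $\beta$ is the coboundary of a unique section $\rho_N$ of $\cG(\Sigma,N)/\cG$.

For $N'$ close to $N$, the sheaf $\cG(\Sigma,N')$ is contained in $\cG(\Sigma,N+\epsilon\Sigma)$, where $\epsilon>0$ is small. By uniqueness, $\rho_N$ is locally constant in $N$, hence constant. By uniqueness again, it is compatible with enlarging $\Sigma$ and $W$. We call it $\rho$. For an admissible $\Delta$, we use $(1-\epsilon)\mu^*\Delta+\epsilon N$ and obtain (i).

Statement (ii) holds because $\beta\ne0$ on $W\setminus\Sigma_0$. The first part of (iii) follows from (i). If $D\not\subset\operatorname{Supp}\Delta$, then (i) shows that $\divi\rho_D+\Delta$ is effective on the normalization of $D$. It is also $\Q$-linearly trivial, so it is zero.
\end{proof}

Let us apply this to $\alpha$. Define $E$ by $(x^4,u^4,y^4)\cO_W=\cO_W(-12E)$. Since $z^3=-xu-y^2$, a monomial of weight $d$ vanishes at least on $dE$. We represent $\alpha_0$ by a homogeneous \v Cech cocycle for the covering by $(x\ne0)$, $(u\ne0)$, $(y\ne0)$. As its weight is $-1$, its product with $\Omega$ is a cocycle of $\cG$ for the covering by the open sets where $x^4$, $u^4$, $y^4$ generate the above ideal. By the Mayer--Vietoris sequence, the pull-back of $\alpha$ extends to a class in $H^1(W,\cG)$.

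By (\ref{eq:mono}), every elephant $S$ satisfies $\mu^*S\ge3E$. Thus $\mu^*H-E$ is big, and we obtain a polar part $\rho$ of $\alpha$. The divisor $\frac13S+\frac23A$ is admissible for every effective $A\sim_\Q H$. By moving $A$ in Proposition \ref{prop:polar} (iii), we see that a divisor along which $\rho\ne0$ is contained in every elephant. By Corollary \ref{cor:prime}, we conclude that {\it $|H|$ consists of one prime divisor $S$}. The only pole of $\rho$ on $X$ is a logarithmic pole along $S$.

Let $s$ be the equation of $S$ and $d\ge3$ its weight. Note that $q_n$ is the dimension of the restriction of $H^0(X,nH)$ to $S$, and $q_1=0$.

The class $\alpha$ vanishes on a Stein neighborhood of any point other than $p$. So on such a neighborhood, $\rho$ is the polar part of a meromorphic section $\eta$ of $\Omega^1\otimes\omega$. Let $G$ be a divisor over this neighborhood, with valuation $w$. By Proposition \ref{prop:polar} (i), at a general point of $G$ we have
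\begin{equation}\label{eq:eta}
\eta\in\Omega^1(\log G)(\lfloor\mu^*K_X+w(\Delta)G\rfloor)\quad\text{for every admissible }\Delta.
\end{equation}
Also, $\rho_S$ is regular wherever $X$ and $S$ are smooth. We call a curve $C\subset\Sing S$ a {\it polar curve} if $\rho_S$ has a pole along a curve over $C$ in the normalization of $S$.

\begin{lem}\label{lem:rho}
\begin{enumerate}
\item[(i)] Some polar curve passes through $p$. In particular, $S$ is not normal at $p$.
\item[(ii)] Let $C$ be a polar curve along which $S$ has transversal type $A_1$, $A_2$, $A_3$ or $A_4$. Let $w$ be the valuation of the exceptional divisor which meets the transform of $S$ in the minimal embedded resolution. Thus $w(S)=2,6,4,10$ respectively. Then $w(\Delta)\ge1$ for every admissible $\Delta$. In particular, $d\le w(S)$.
\item[(iii)] We have $q_2,q_3\le1$ and $q_4,q_6\le2$. If $q_6=2$, then $H^3$ is an integral combination of the degrees $H\cdot C$ of the curves $C\subset\Sing S$.
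\end{enumerate}
\end{lem}

\begin{proof}
(i) Otherwise $\rho_S/\Omega$ is holomorphic on the normalization of $S^\#\subset V$. Let $\tilde V\to V$ be the blow-up with weights $(3,3,3,2)$, which has only quotient singularities. Take a resolution of $\tilde V$ on which the transform of $S^\#$ is smooth. The residue sequence and the trace map to $\tilde V$ show that $\alpha_0$ comes from $H^1(\tilde V,\Omega^{[1]})$. But $\tilde V$ is the total space of an orbifold line bundle, so all weights on this group are non-negative. This contradicts Lemma \ref{lem:alpha}.

(ii) If $w(\Delta)<1$, then $\eta$ is logarithmic along this exceptional divisor by (\ref{eq:eta}), and its residue along the transform of $S$ has no pole. For the last claim, take $\Delta=\frac1dS+(1-\frac1d)A$ with $A$ general.

(iii) Let $\sigma\in H^0(nH)$ have weight at least $n$, and assume that $\sigma|_S\ne0$. Then $\frac1n\divi\sigma$ is admissible, so $\rho_S^{\,n}\sigma$ is a nonzero constant. Thus the sections of weight at least $n$ restrict to a space of dimension at most $1$ on $S$. There is no monomial of character $n$ and weight less than $n$ for $n=2,3$. For $n=4$ and $n=6$ there is exactly one, namely $1$ and $z$. This gives the bounds.

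If $q_6=2$, then such a section $\sigma$ exists. Hence $-\divi\rho_S$ is an effective integral divisor of degree $H^3$, and it lies over the polar curves.
\end{proof}

Next we look at the basket of $X$, normalized by $0<b\le r/2$. The point $p$ contributes $(1,2)$ and $(1,4)$. Let $\mathcal B$ be the rest of the basket. By \cite{KMMT} and \cite[10.3]{YPG}, the sum of $r-1/r$ over the whole basket is at most $24$. Together with (\ref{eq:RR}) for $H$ and $2H$, this gives
\begin{equation}\label{eq:basket}
\sum_{\mathcal B}\Big(r-\frac1r\Big)\le\frac{75}4,\qquad
\sum_{\mathcal B}b=4+q_2,\qquad
H^3=\frac54+q_2-\sum_{\mathcal B}\frac{b^2}r.
\end{equation}
Following \cite{CC}, write each $(b,r)\in\mathcal B$ as a sum of vectors $(1,m)$ and $(1,m+1)$, where $m=\lfloor r/b\rfloor$. Let $\mathcal B_0$ be the list of the second entries of all these vectors, and $n_m$ the multiplicity of $m$ in $\mathcal B_0$. The formulas of \cite{CC} (see also \cite[Section 3.2]{CJ}), which follow from (\ref{eq:RR}), become
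\begin{equation}\label{eq:CC}
\begin{gathered}
n_2=1+3q_2-q_3,\qquad n_3=2+2q_3-q_4,\qquad n_{\ge4}=1-2q_2-q_3+q_4,\\
q_6=-2+q_2+2q_3+q_4+n_5+2n_{\ge6}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:vol}
We have $H^3<1/2$.
\end{lem}

\begin{proof}
We use the inequality $\sum b^2/r\ge(\sum b)^2/\sum r$. If $q_2=0$, then $\mathcal B$ has at most four elements, so $\sum r\le20$ and $H^3\le\frac54-\frac{16}{20}$.

If $q_2=1$, then Lemma \ref{lem:rho} (iii) and (\ref{eq:CC}) show that $\mathcal B_0$ is $(2,2,2,2,3)$, $(2,2,2,3,3)$, or $(2,2,2,2,r)$ with $r\ge4$. In each case $\sum b^2/r>2$, so $H^3<\frac14$.
\end{proof}

\section{Extractions from a very general fiber}\label{sec:extract}

We keep $X$, $p$ and $S$ as above. The following is the key step, and it is where Lemma \ref{lem:general} (c) is used.

\begin{prop}\label{prop:key}
Let $v$ be the valuation of an exceptional divisor over $X$ with discrepancy $a$. Assume that $v(S)>a$.

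Then every $T\in|nH|$ with $n\ge1$ and $v(T)\ge na$ contains $S$.
\end{prop}

\begin{proof}
Suppose that $T$ does not contain $S$. Let $M$ be a general member of the pencil spanned by $nS$ and $T$. This pencil has no fixed component, and $v(M)\ge na$.

({\bf Step 1}) We construct a weak $\Q$-Fano model. Take a log resolution $g$ of the pencil and of $S$ on which $v$ appears. For its exceptional divisors $G_i$, let $a_i$ be the discrepancy, and let $m_i\le s_i$ be the multiplicities of $M/n$ and $S$. Then $\gamma_0:=\min a_i/m_i\le1$.

Choose general rational numbers $e_i>0$ such that $g^*H-\sum e_iG_i$ is ample. Let $A'$ be the image in $X$ of a general effective $\Q$-divisor in this class. For $0<\epsilon'\ll\epsilon\ll1$, put
\[
\gamma:=\min_i\frac{a_i-\epsilon s_i-\epsilon'e_i}{m_i}.
\]
The minimum is attained by a single divisor $F$, and $a_F=\gamma_0m_F$. By evaluating at $v$, we see that $1-\gamma-\epsilon$ is at least a fixed positive multiple of $\epsilon$. Hence $\gamma+\epsilon+\epsilon'<1$, and $s_F>a_F$.

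For a general effective $A\sim_\Q H$, the boundary
\[
\Gamma:=\frac\gamma nM+\epsilon S+\epsilon'A'+(1-\gamma-\epsilon-\epsilon')A\sim_\Q H
\]
gives a klt pair. For this pair, $F$ has discrepancy $0$ and all other exceptional divisors have positive discrepancy. Let $f\colon Y\to X$ be the extraction of $F$ (\cite[Corollary 1.4.3]{BCHM}). Then $(Y,\Gamma_Y)$ is terminal, $K_Y+\Gamma_Y\sim_\Q0$, and $\Gamma_Y$ is big. We denote the transforms of $S$ and $F$ by the same letters. We have
\[
-K_Y\sim S+\ell F,\qquad\ell:=s_F-a_F\in\Z_{>0}.
\]

The divisor $-K_Y\sim_\Q\frac{\gamma_0}nM_Y+(1-\gamma_0)f^*H$ is movable. So the $(-K_Y)$-MMP contracts no divisor, and it ends with a model $Y'$ on which $L:=-K_{Y'}$ is nef and big. Its steps are crepant for the terminal pair $(Y,\Gamma_Y)$, so each of them is the inverse of a terminal flip. Note that $h^0(L)=1$ and $q(L)=0$.

For small $\theta>0$, the class $-K_Y$ is a positive combination of $S$ and the ample class $f^*H-\theta F$. Hence no divisor other than $S$ is contracted by $L$.

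The center $f(F)$ is a point. Indeed, suppose that it is a curve $C$. By \cite{Km2}, it contains no singular point of quotient type, so $H\cdot C\ge\frac14$. Along $C$, the divisors $S$ and $M$ have multiplicities at least $2$ and $n$. Then $nH^3=H\cdot S\cdot M\ge n/2$, which contradicts Lemma \ref{lem:vol}.

({\bf Step 2}) We show that $H^1(Y',\cF_{Y'})=0$. Suppose that $\beta$ is a nonzero element. It is nonzero on the smooth locus, since $\cF_{Y'}$ is reflexive. We apply Proposition \ref{prop:polar} to $\beta$ with $E=0$, and move $\Delta$ in the semiample class $L$. It follows that the polar part of $\beta$ is a logarithmic pole along $S$, that $L$ contracts $S$ to a point, and that the residue has neither zeros nor poles.

We then have $\ell^2L\cdot F^2=L^3>0$. Proposition \ref{prop:eff} gives $q(S)\ge1$ and $q(F)\ge1$. By (\ref{eq:super}) and induction, $q(jF)\ge1$ for all $j\ge1$. Since $q(S+\ell F)=0$, equality holds in (\ref{eq:super}) for $S$ and $\ell F$, and $q(S)=1$. Let $J$ be the set of points where $S$ is not Cartier. At these points $\ell F$ is Cartier, so $S\sim-K$ there. By (\ref{eq:RR}), we obtain
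\begin{equation}\label{eq:J}
\sum_{\text{baskets of }J}\frac{b(r-b)}{2r}=1.
\end{equation}

Pull back the index one cover of the image point of $S$. On a neighborhood of a connected component $S^\#$ of the preimage of $S$, we obtain a cyclic cover, of degree $N$ say. It is \'etale in codimension one and has Gorenstein terminal singularities. Its canonical sheaf has a generator $\omega$ on which $\Z_N$ acts faithfully.

The residue divided by $\omega$ is a nonzero constant on each component of $S^\#$. Therefore $S^\#$ has $N$ components $S_i$, which are permuted cyclically. Up to a scalar, we have
\[
\beta=\sum_i\zeta^ic_1(S_i)\otimes\omega
\]
on the smooth locus, where $\zeta$ is a primitive $N$-th root of unity. If all $S_i$ are Cartier over some point of $S$, then $S$ is defined by a norm and is Cartier at that point. In particular, $J$ contains no quotient singularity.

The basket of a non-quotient point consists either of at least two copies of one pair $(b,r)$, or of $(1,4)$ and at least one $(1,2)$ (\cite[6.4]{YPG}). So (\ref{eq:J}) shows that all points of $J$ have the same index $r\in\{2,3\}$. Since $L|_S\equiv0$, Reid's formula shows that $\chi(\cO_S(jL))=\chi(jL)-\chi(jL-S)$ depends only on $j$ modulo $r$.

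We have $h^2(\cO_S(jL))=0$ for $j\ge0$, because $K+S\sim-\ell F$. We also have $h^1(\cO_S)=h^1(-\ell F)=h^0(\cO_{\ell F})-1=0$, because $L\cdot F^2>0$. Thus $\chi(\cO_S(rL))=1$, and $\cO_S(rL)$ has a nonzero section. On $S^\#$, it is a constant multiple of $\omega^{-r}$. Hence $N=r$ is prime.

Let $U'$ be a punctured neighborhood, in the cover, of a point over $J$. The map $c_1\colon\Pic(U')\otimes\C\to H^1(U',\Omega^1)$ is injective. Indeed, $\Pic(U')$ injects into $H^2(U',\Z)$, which is of type $(1,1)$. Moreover, on a resolution, $H^1(\Omega^1(\log\Sigma_0))$ injects into $H^1(U',\Omega^1)$, since the dual of the relevant local cohomology is $H^2(\Omega^2(\log\Sigma_0)(-\Sigma_0))=0$ (cf.\ \cite{NS}, \cite{St}).

The class $\beta$ is locally trivial on $Y'$, so $\sum\zeta^i[S_i]=0$ in $\Pic(U')\otimes\C$. As $N$ is prime, the $[S_i]$ are all equal in $\Pic(U')\otimes\Q$, and their sum is zero. So each $S_i$ is $\Q$-Cartier at this point, hence Cartier (\cite[Lemma 5.1]{Km1}). This contradicts the definition of $J$.

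({\bf Step 3}) We count moduli. Multiplication by $s$ shows that $H^0(\cF_X)\subset H^0(\Omega^{[1]}_X)=0$. By (\ref{eq:dual}), Step 2 and Lemma \ref{lem:general} (c), we have
\[
\tau(Y')\ge\dim T^1_{Y'}-h^0(\Theta_{Y'})+1\ge\dim T^1_X-h^0(\Theta_X)+1\ge\tau(X).
\]
By Propositions \ref{prop:flip} and \ref{prop:div}, it follows that $Y'=Y$ and that $f(F)$ is a singular point of quotient type. Moreover $q(S)\le q(H)=0$ on $Y$. By Proposition \ref{prop:eff}, the anticanonical morphism $\pi\colon Y\to Z$ must contract $S$ to a curve. Note that $p\in S\subset Y$, and that $Y$ has only quotient singularities and $A_{1,2}/4$-singularities.

({\bf Step 4}) We describe $S$ near $p$. Let $Z^\#$ be the index one cover of $(Z,\pi(p))$, and $Y^\#\to Z^\#$ the induced crepant morphism. Its fibers have dimension at most one, so $Z^\#$ is a cDV double point $(\varphi=0)\subset\C^4$ (\cite[5.35]{KM98}). The covering group has a subgroup $\langle\sigma\rangle\simeq\Z_4$. It fixes every singular point of $Y^\#$ and acts freely on $Z^\#$ outside the origin.

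Let $a_1,\dots,a_4$ and $e$ be the characters of the coordinates $x_1,\dots,x_4$ and of $\varphi$. Then $\sum a_i-e$ is odd, and at most one $a_i$ is even. Since $\varphi$ has a quadratic term, exactly one is even, say $a_4$. By freeness, $\varphi$ contains a power of $x_4$, so $e$ is even. The quotient by $\langle\sigma\rangle$ is canonical. Hence
\[
\kappa(x_1x_2x_3x_4)\ge\kappa(\varphi)+1
\]
for every weighting $\kappa$ with positive entries in $\Z^4+\Z\cdot\frac14(a_1,\dots,a_4)$ (\cite[Theorem 4.6]{YPG}). Taking $\kappa=(\frac12,\frac12,\frac12,1)$, we find that $\varphi$ has a quadratic term in $x_1,x_2,x_3$. We are free to replace $\sigma$ by $\sigma^{-1}$.

If $e=0$, we can write $\varphi=x_1x_2-g(x_3,x_4)$ with $(a_1,a_2,a_3)=(1,3,1)$. The weighting $\frac14(1,3,1,2)$ violates the inequality, so $a_4=0$.

If $e=2$, then $a_4=2$. The weighting $\frac14(1,1,1,2)$ violates the inequality, so $a_1,a_2,a_3$ are not all equal. For the weightings given by $\sigma^{\pm1}$, the left side is then at most $\frac94$, which forces $\kappa(\varphi)=\frac12$. Hence we can write $\varphi=x_1^2+x_2^2-g(x_3,x_4)$ with $(a_1,a_2)=(1,3)$.

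In both cases, $Z^\#=(\xi\xi'=g(x_3,x_4))$. Either $x_4$ is invariant, or $\sigma$ exchanges the $\xi$-axis and the $\xi'$-axis. The crepant partial resolution $Y^\#$ is covered by charts $(\xi_j\xi_j'=g_j(x_3,x_4))$, where $g=g_1\cdots g_k$ (cf.\ \cite[Section 5]{IW}). Their origins are the nodes of the chain of curves $(x_3=x_4=0)$.

A point $p^\#$ over $p$ is the origin of a chart for which $(g_j=0)$ is an ordinary cusp. Thus $x_3,x_4$ are part of a coordinate system at $p^\#$. There is no invariant coordinate in (\ref{eq:A}), so $\sigma$ reverses the chain. Hence $p^\#$ is the only singular point of $Y^\#$, and $g_j$ divides no other $g_i$. Therefore no exceptional divisor lies over $(g_j=0)$. We conclude that
\[
S^\#=(h(x_3,x_4)=0)\quad\text{near }p^\#,
\]
where $h$ is reduced and prime to $g_j$. By Lemma \ref{lem:rho} (i), this surface is not normal. So $h$ has no linear term, and $d\ge5$.

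({\bf Step 5}) We show that $\alpha$ vanishes near $p$. Since $d\ge5$, we may take $\Delta=\frac15S+\frac45A$ in (\ref{eq:eta}). So, as a form with values in $\omega_Y$, the form $\eta$ is logarithmic along every divisor $w$ with $w(S+\ell F)<5$.

Let $R$ be a component of a general fiber of $S\to\pi(S)$. The branch of $S$ containing $R$ is smooth and has degree $-2$ on $R$. Hence the rest of $S+\ell F\sim-K_Y$ has degree $2$ on $R$. At each point of $R$, at most two blow-ups along curves in this branch separate it from the rest. The last exceptional divisor satisfies $w(S+\ell F)\le4$. Thus $\rho_S$ has no pole on $R$. If $\omega$ generates the canonical sheaf of $Z^\#$, then $\rho_S/\omega$ is constant on such curves $R$.

Take a general point of the $\xi_j$-axis near $p^\#$, and restrict $\eta/\omega$ to the slice $\xi_j=\mathrm{const}$ through it. We obtain a meromorphic $1$-form in $x_3,x_4$, with a logarithmic pole along $(h=0)$. Its pull-back to a neighborhood of $p^\#$ has residue $\rho_S/\omega$, since both residues are constant on the fibers. Hence $\alpha$, which is the coboundary of $\rho$, vanishes near $p$. This contradicts Lemma \ref{lem:alpha}.
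\end{proof}

\begin{cor}\label{cor:small}
\begin{enumerate}
\item[(i)] We have $q_2=q_3=0$ and $q_4,q_5\le1$. If $d\ge5$, then a section of $5H$ which is nonzero on $S$ contains both monomials $x$ and $u$ at $p$.
\item[(ii)] If a quotient singularity of index $r$ lies on a curve in $\Sing S$, then $q_n=0$ for $n<r$, and $q_r\le1$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Since $S$ is not normal at $p$, its equation does not contain both $x$ and $u$. Suppose that it does not contain $u$. The valuation $v$ with weights $\frac14(5,1,3,2)$ has discrepancy $\frac14$, and $v(S)\ge\frac54$. A section of $nH$ has $v\ge n/4$ for $n=2,3$. The same holds for $n=4$ or $5$ if it does not contain the monomial $1$ or $u$, respectively. Now we apply Proposition \ref{prop:key}. If $d\ge5$, we can also exchange $x$ and $u$.

(ii) The valuation $v$ with weights $\frac1r(1,a,r-a)$ has discrepancy $\frac1r$. We have $v(S)>\frac1r$, since $S^\#$ is singular. A section of $nH$ has $v\ge n/r$ if $n<r$, and also if $n=r$ and it vanishes at the point.
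\end{proof}

\section{Application to the $\Q$-smoothing problem}\label{sec:proof}

It remains to study the curves in $\Sing S$. Let $\cC_n$ be the quotient of $\cO_S(nH)$ which is locally the invariant part of $(\cO_{S^\#}/\mathfrak c)(nH)$, where $\mathfrak c$ is the conductor ideal of $S^\#$. It is a sheaf of pure dimension one. We put
\[
c(n):=\chi(\cC_n),\qquad\delta:=\sum_{C\subset\Sing S}\delta_C\,H\cdot C,
\]
where $\delta_C$ is the $\delta$-invariant of the transversal singularity of $S$ along the curve $C$. Let $\tilde C$ denote the normalization of $C$.

\begin{lem}\label{lem:cond}
\begin{enumerate}
\item[(i)] We have $c(0)\ge1$. For $n\ge1$, the map $H^0(X,nH)\to H^0(\cC_n)$ is surjective, and $c(n)=h^0(\cC_n)\le q_n$.
\item[(ii)] The function $c(n)-n\delta$ is a sum of periodic functions. Their periods are the indices of the points of $X$ on the curves in $\Sing S$.
\item[(iii)] Let $C\subset\Sing S$ be a curve. Suppose that $n=0$, or that $n>0$ and $\deg\lfloor nH|_{\tilde C}\rfloor<0$. Then, at every point of $C$, each function of character $n$ on the normalization of $C^\#$ belongs to $\cO_{C^\#}$.
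\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $g\colon\tilde S\to S$ be a resolution. Since $\omega_S\simeq\cO_S$, the trace map embeds $g_*\cO(K_{\tilde S}+\lceil ng^*H\rceil)$ in $\cO_S(nH)$. The cokernel maps onto $\cC_n$ with a kernel of finite length. We have $H^1(\cO_S(nH))=0$ for $n\ge0$, and the sections of $\cO_S(nH)$ lift to $X$.

For $n\ge1$, the subsheaf has no higher cohomology by the Kawamata--Viehweg vanishing theorem. For $n=0$, the map $H^2(\omega_{\tilde S})\to H^2(\omega_S)$ is bijective because $S$ is irreducible. Hence $H^1(\cC_n)=0$ for all $n\ge0$, and (i) follows.

(ii) Filter the sheaves $\cO_{S^\#}/\mathfrak c$ so that the graded pieces are sheaves of finite length or sheaves of rank one on the curves $C^\#$. Up to sheaves of finite length, the latter are line bundles on the normalizations. The Euler characteristic of the invariant part of a twist of such a line bundle is linear in $n$, up to a fractional part at each non-Gorenstein point.

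(iii) The invariant part of $\cO_{C^\#}(nH)$ is a quotient of $\cC_n$, so its $H^1$ vanishes. It is a subsheaf of $\cO_{\tilde C}(\lfloor nH\rfloor)$ of finite colength, and by assumption it has the same global sections. So the two sheaves are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:small}, we have $q_1=q_2=q_3=0$ and $q_4\in\{0,1\}$. We derive a contradiction in each case.

({\bf Case 1}) Assume that $q_4=0$. By (\ref{eq:CC}), we have $\mathcal B_0=(2,3,3,r)$ with $r\ge4$. Since $H^3>0$, we have $\sum b^2/r<\frac54$. This sum is at least $\frac43$ if $r=4$, and at least $\frac98+\frac1r$ otherwise. So $r\ge9$.

If $\mathcal B=\{(1,2),(1,3),(1,3),(1,r)\}$, then (\ref{eq:RR}) gives $q_5=-1$, which is impossible. The other possibilities are
\[
\{(2,5),(1,3),(1,r)\}\quad\text{and}\quad\{(3,8),(1,r)\}.
\]
For these, (\ref{eq:RR}) gives $(q_5,q_6,q_7,q_8)=(0,0,0,1)$ and $(0,0,0,2)$ respectively.

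By Corollary \ref{cor:small} (ii), all points on the curves in $\Sing S$ have index at most $5$. So the function $c$ is killed by $(1+t+t^2)(1-t^4)(1-t^5)$, where $t$ is the shift operator. Explicitly,
\[
c(0)+c(1)+c(2)+c(9)+c(10)+c(11)=c(4)+2c(5)+2c(6)+c(7).
\]
By Lemma \ref{lem:cond} (i), the left side is positive and the right side is zero. This is a contradiction.

({\bf Case 2}) Assume that $q_4=1$. By Corollary \ref{cor:small} (ii), all points on the curves in $\Sing S$ have index at most $4$. So the degree of such a curve lies in $\frac1{12}\Z$. It lies in $\frac14\Z$ unless the curve contains a point of index $3$.

We claim that $q_6\le1$. If $q_6=2$, then (\ref{eq:basket}) and (\ref{eq:CC}) give $\mathcal B_0=(2,3,5,r)$ with $6\le r\le9$. If $(1,3)\notin\mathcal B$, then $(2,5)\in\mathcal B$ and $0<H^3<\frac14$. If $(1,3)\in\mathcal B$, then $H^3$ is $\frac{13}{60}-\frac1r$ or $\frac7{132}$, which is not in $\frac1{12}\Z$. Both contradict Lemma \ref{lem:rho} (iii).

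By Lemma \ref{lem:cond}, we now have
\begin{equation}\label{eq:delta}
12\delta=c(4)+c(5)+c(6)-c(0)-c(1)-c(2)\le c(5)+c(6)\le2.
\end{equation}
Let $C$ be a polar curve through $p$, and put $h:=H\cdot C$. Then $h\in\{\frac1{12},\frac16\}$ and $\delta_C\le2$. So the transversal type along $C$ is one of $A_1,\dots,A_4$. By Lemma \ref{lem:rho} (ii), it is not $A_1$, and $d\in\{3,5,7,9\}$.

The action of $\C^*$ degenerates $S^\#$ to the zero scheme of the lowest weight part of $s$. It degenerates each branch of $C^\#$ to an orbit in $V\setminus\{0\}$ along which this scheme is singular. If $d=5$, the scheme is $(yz=0)$, which has normal crossings on $V\setminus\{0\}$. Then the transversal type would be $A_1$. Hence $d\ne5$.

({\bf Case 2a}) Assume that $d\in\{7,9\}$. Then the transversal type is $A_4$. By (\ref{eq:delta}), we have $h=\frac1{12}$ and $c(5)=1$, and $C$ is the only curve in $\Sing S$. Take $T\in|5H|$ whose equation is nonzero in $\cC_5$.

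At a general point of $C$, write $S=(t_1^2=t_2^5)$. The valuation $w$ of Lemma \ref{lem:rho} (ii) has weights $(5,2)$, and the conductor is $(t_1,t_2^2)$. Thus $w(T)\in\{0,2\}$. By (\ref{eq:mono}), the divisor
\[
\Delta:=\epsilon S+\frac{1-\epsilon}5T,\qquad\epsilon:=\frac2{5d-3},
\]
is admissible. The inequality $w(\Delta)=10\epsilon+\frac{1-\epsilon}5w(T)\ge1$ forces $d=7$ and $w(T)=2$. In particular, $C\subset T$.

The lowest weight part of $s$ is $z^2$ times a linear form in $x,u$. Its zero scheme is singular only along $(z=0)$. By Corollary \ref{cor:small} (i), the lowest weight part of the equation of $T$ is $\lambda x+\lambda'u$ with $\lambda\lambda'\ne0$. On the limit orbit of a branch of $C^\#$, we therefore have
\[
z=\lambda x+\lambda'u=xu+y^2=0,
\]
so $x$ and $y$ are nonzero there. Hence $x/y$ is a unit on the normalization of $C^\#$. It has character $2$, so it does not lie in $\cO_{C^\#}$.

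On the other hand, $h\notin\frac14\Z$. So $2H|_{\tilde C}$ has fractional part at least $\frac13$ at some point of index $3$. Since its degree is $\frac16$, we have $\deg\lfloor2H|_{\tilde C}\rfloor<0$. This contradicts Lemma \ref{lem:cond} (iii).

({\bf Case 2b}) Assume that $d=3$. We may assume that the linear part of $s$ is $x$. Then
\[
S^\#\simeq(y^2+z^3+u\psi(u,y,z)=0)
\]
for some $\psi$. This is a deformation of an ordinary cusp with parameter $u$. Each fiber has at most one singular point, which is a node or a cusp. Thus the transversal type along $C$ is $A_2$, and $C^\#$ is smooth at $p$ with parameter $u$. In particular, $H|_{\tilde C}$ has fractional part $\frac14$ at $p$.

For $n=1,2,3$, we have $\deg\lfloor nH|_{\tilde C}\rfloor\le n(h-\frac14)<0$. By Lemma \ref{lem:cond} (iii), the curve $C^\#$ is smooth at every point. We regard $C$ as an orbifold curve and use orbifold degrees.

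Let $j$ be the number of $A_{1,2}/4$-singularities on $C$. At each of them, the smooth invariant curve $C^\#\subset V$ is tangent to the $x$-axis or the $u$-axis, say the latter. Translate $x,y,z$ by functions of $u$, and absorb the new terms of the equation, which are divisible by $u$, into $x$. We may then assume that $C^\#$ is the $u$-axis in (\ref{eq:A}).

Extend the conormal bundle $\mathcal N$ of $C$ over these points by the basis $dy,dz$. Since $\Omega=du\wedge dy\wedge dz/u$, adjunction gives
\[
\deg\omega_C+\deg\mathcal N=-h',\qquad h':=h+j/4.
\]
The quadratic part of $s$ along $C$ has rank one. So it is a nonzero rational section $s_2$ of $\mathcal N_1^{\otimes2}(H)$ for a line subbundle $\mathcal N_1\subset\mathcal N$. Since the cusp is ordinary, the cubic part gives a nonzero rational section $s_3$ of $(\mathcal N/\mathcal N_1)^{\otimes3}(H)$.

Both sections are regular outside the $j$ points above. At these points, the substitution $x=-(y^2+z^3)/u$ shows that their poles have degree at most $\frac14$. Let $e$ be the degree of the zeros of $s_2$ at the other points. Then
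\[
2\deg\mathcal N_1\ge e-h',\qquad3\deg(\mathcal N/\mathcal N_1)\ge-h',
\]
and we obtain
\begin{equation}\label{eq:last}
\deg\omega_C\le-\frac{h'}6-\frac e2<0.
\end{equation}

The curve $C$ contains $p$ and a point of index $3$. It has a third orbifold point, since otherwise $h\in\frac14+\frac13\Z$. By (\ref{eq:last}), there are exactly three, of orders $4$, $3$ and $2$. Thus $\deg\omega_C=-\frac1{12}$. At the point of type $\frac12(1,1,1)$, the function $s$ is odd, so $s_2$ vanishes there. Hence $e\ge\frac12$, which contradicts (\ref{eq:last}). The theorem is proved.
\end{proof}

\begin{rem}\label{rem:left}
Suppose that a $\Q$-Fano $3$-fold $X$ has no $\Q$-smoothing. Then $h^0(-K_X)=0$ by Theorem \ref{thm:main}, and the basket contains $(1,4)$ by \cite[Theorem 1.1]{S2}. Since $b(r-b)/r\le\frac13(r-\frac1r)$, formula (\ref{eq:RR}) gives
\[
(-K_X)^3=-6+\sum\frac{b(r-b)}r\le-6+\frac34+\frac13\Big(24-\frac{15}4\Big)=\frac32.
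\]
Our argument needs an elephant to carry the polar part of $\alpha$, and it does not decide whether such an $X$ exists.
\end{rem}

\end{document}
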